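\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dz}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}

\title{Mixing pseudo-rotations with a minimal number of ergodic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
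Consider a closed symplectic manifold of dimension at least four with a
Hamiltonian circle action whose fixed points are isolated. We show that it
carries a Hamiltonian pseudo-rotation which is mixing for the symplectic volume,
and whose only other ergodic measures are the Dirac masses at the fixed points.
This removes the toric hypothesis from a theorem of Le Roux and Seyfaddini and
replaces ergodicity by mixing. The examples are smooth limits of conjugates of a
single rotation, and can be taken arbitrarily close to the identity.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to construct Hamiltonian diffeomorphisms, in
dimension four and higher, which have as few invariant measures as symplectic
topology allows and which are mixing. As in \cite{LS}, a \textbf{pseudo-rotation}
is a Hamiltonian diffeomorphism with finitely many periodic points. A map $f$
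preserving a probability measure $\mu$ is \textbf{mixing} if
$\mu(A\cap f^{-m}B)\to\mu(A)\mu(B)$ for all measurable sets $A,B$.

Ergodic pseudo-rotations of surfaces go back to Anosov and Katok \cite{AK}. Fayad
and Katok \cite{FK} found examples with only three ergodic measures; weakly
mixing and analytic versions are due to Kunde \cite{Ku} and Delaporte \cite{De},
respectively. In higher dimensions, Le Roux and Seyfaddini \cite[Theorem 1]{LS}
proved that a closed toric manifold with $\ell$ fixed points has a
pseudo-rotation with exactly $\ell+1$ ergodic measures. They left open whether
the toric hypothesis is needed.

Mixing is harder to obtain. When the conjugation method converges very fast, its
limit is \emph{rigid}: a sequence of iterates tends to the identity, which rules
out mixing. Rigidity is in fact forced for large classes of pseudo-rotations
\cite{Br,AFLXZ,GG,JS}. Very recently, Wang, Yu and Zhou \cite{WYZ} constructed
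mixing pseudo-rotations of the disc and of the sphere. Their products give
examples on $S^2\times\dots\times S^2$, and examples on balls are announced in
\cite[\S1.4]{WYZ}. These higher dimensional maps have additional ergodic
measures, carried by invariant spheres or by an invariant hyperplane.

Our main result gives mixing and the minimal number of ergodic measures together,
and requires only a circle action.

\begin{theo}\label{th:main}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension at least
four, with a Hamiltonian circle action having a finite number $\ell$ of fixed
points. Every $C^\infty$ neighborhood of the identity contains a non-degenerate
Hamiltonian pseudo-rotation $f$ such that:
\begin{enumerate}
\item $f$ is mixing for the normalized symplectic volume;
\item $f$ has exactly $\ell+1$ ergodic measures, namely this volume and the Dirac
masses at the fixed points of the action.
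\end{enumerate}
\end{theo}

The theorem applies to every toric manifold of dimension at least four, since a
generic circle in the torus has the same fixed points as the torus. For instance,
$\mathbb{C}P^2$ has a mixing pseudo-rotation with four ergodic measures. It also
applies to complex Grassmannians, flag manifolds and the other coadjoint orbits
of compact groups of dimension at least four, most of which are not toric.

The moment map of the action is a perfect Morse function, so $\ell$ is the sum of
the Betti numbers of $M$. By the homological Arnold conjecture \cite{FO,LT}, no
non-degenerate Hamiltonian diffeomorphism of $M$ has fewer than $\ell+1$ ergodic
measures.

We deduce Theorem \ref{th:main} from a statement in which the action need not be
Hamiltonian, the fixed set is arbitrary and the angle is prescribed. Let
$(S_t)_{t\in\T}$ be an effective symplectic action of $\T=\R/\Z$, and let $k_0$
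be the least common multiple of the orders of its finite stabilizers. Write
$\dz t$ for the distance from $t$ to $\Z$. An irrational number $\alpha$ is
\textbf{admissible} if the denominators of its convergents have a subsequence
$q_1<q_2<\cdots$, with infinitely many terms prime to $k_0$, such that
$Q_n=1/\dz{q_n\alpha}$ satisfies
\begin{equation}\label{eq:adm}
\log q_n=o(\log Q_n),\qquad \log\log Q_{n+1}=o(\log Q_n).
\end{equation}
Admissible numbers are dense (Section \ref{sec:why}). For an open set
$U\subset M$, let $\Ham_c(U)$ be the group of time-one maps of Hamiltonians with
compact support in $U$. Let $\cA_\alpha(U)$ be the $C^\infty$ closure of
$\{HS_\alpha H^{-1}:H\in\Ham_c(U)\}$.

\begin{theo}\label{th:general}
Let $S$ be an effective symplectic circle action on a closed connected symplectic
manifold $M$ of dimension at least four, and let $\alpha$ be admissible. Let
$U\subset M\setminus\Fix(S)$ be a non-empty connected $S$-invariant open set.
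For a dense set of $f\in\cA_\alpha(U)$, the normalized volume of $U$ is mixing
and is the only $f$-invariant probability measure carried by $U$.
\end{theo}

If $S$ has no fixed point, the choice $U=M$ gives uniquely ergodic mixing
symplectomorphisms. In this setting, minimal ones were obtained by
Hern\'andez-Corbato and Presas \cite{HP}. In the setting of Theorem
\ref{th:main}, removing finitely many orbits from $M\setminus\Fix(S)$ gives mixing
pseudo-rotations with any prescribed number $k\geq\ell+1$ of ergodic measures.

There are three difficulties. The first is to equidistribute \emph{all} orbits
without the action-angle coordinates which are used in \cite{LS} to move boxes
around. We use rapidly oscillating Hamiltonians instead. They act on orbit
averages as Markov operators, and equidistribution comes from the uniqueness of a
stationary measure. The second is to defeat rigidity. We do so by a small
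perturbation of $S_\alpha$ inside a thin invariant tube, using one symplectic
plane transverse to the orbits. The third is that mixing concerns all large
times, whereas equidistribution is achieved by returning to a conjugate of
$S_\alpha$, which is rigid. We therefore return to such a conjugate only on an
invariant set of small volume at a time, while the tubes elsewhere keep the
correlations small.

Several ingredients have precedents. Keeping a Liouville angle fixed by means of
polynomial bounds on the conjugacies is due to Fayad and Saprykina \cite{FS}.
Conjugating by long products whose common factors cancel before one
differentiates is the principle behind the convergence proof in \cite{WYZ}.
Mixing by shearing, with different frequencies responsible for overlapping ranges
of times, appears in Fayad's work \cite{Fa}. The control of invariant measures
through open conditions follows \cite{FH,FK,LS}.

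Our method does not apply to surfaces, and we do not decide whether a mixing
pseudo-rotation of $S^2$ can have three ergodic measures. We also do not claim
that \eqref{eq:adm} is optimal. Some upper bound on the quality of rational
approximation is necessary, since Anosov-Katok pseudo-rotations with an
exponentially Liouville angle are rigid \cite{JS}.

\subsubsection*{Organization of the paper}
Section \ref{sec:method} states the two key results, Propositions \ref{prop:mix}
and \ref{prop:av}, and derives both theorems from them. Section \ref{sec:prelim}
collects a normal form and some elementary lemmas. The two propositions are
proved in Sections \ref{sec:mix} and \ref{sec:av}, which are independent of each
other.

\section{The conjugation method with a fixed angle}\label{sec:method}

From now on $M,S,\alpha,U$ are as in Theorem \ref{th:general}, and $\dim M=2d$.
The word \emph{invariant}, used alone, refers to $S$. We write $\Vol$ for the
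symplectic volume restricted to $U$ and normalized by $\Vol(U)=1$. Closeness of
diffeomorphisms is meant in the $C^\infty$ topology, and $M$ is given a
Riemannian metric.

\subsection{General scheme}\label{sec:scheme}

For a real function $\varphi\in C(M)$, let $\|\varphi\|$ be its supremum norm and
let $\bar\varphi=\int_\T\varphi\circ S_t\,dt$. For a diffeomorphism $f$, put
\[
|\varphi|_f=\sup_\nu\Big|\int\varphi\,d\nu\Big|,\qquad
C_m(\varphi,f)=\int(\varphi\circ f^m)\,\varphi\,d\Vol,
\]
where $\nu$ ranges over the $f$-invariant probability measures on $M$. The
seminorm $|\cdot|_f$ satisfies
\[
|\varphi|_f\leq\|\varphi\|,\qquad
|\varphi|_{HfH^{-1}}=|\varphi\circ H|_f,\qquad
|\varphi|_{S_\alpha}=\|\bar\varphi\|.
\]
If $f_n\to f$, weak limits of $f_n$-invariant measures are $f$-invariant. Hence,
for fixed $\varphi$ and $c$, \emph{the inequality $|\varphi|_f<c$ is an open
condition on $f$}.

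Let $\cC$ be the space of continuous functions which vanish outside $U$ and have
zero integral. Fix a sequence $\varphi_1,\varphi_2,\dots$ dense in its unit ball.
We will find $f\in\cA_\alpha(U)$, as close to $S_\alpha$ as we wish, such that
\begin{equation}\label{eq:goal}
|\varphi_a|_f=0\quad\text{and}\quad\lim_{m\to\infty}C_m(\varphi_a,f)=0
\qquad\text{for all }a.
\end{equation}
This implies Theorem \ref{th:general}. Indeed, $f$ agrees with $S_\alpha$ outside
$U$, so it preserves $U$ and $\Vol$. By the first condition, an $f$-invariant
probability measure on $U$ annihilates $\cC$, and so equals $\Vol$. By the
second, the autocorrelations of every zero mean function in $L^2(\Vol)$ tend to
zero, which is a classical criterion for mixing. Finally, both conclusions are
preserved under conjugation by $\Ham_c(U)$, which gives density.

\subsection{Why does Theorem \ref{th:general} give pseudo-rotations?}\label{sec:why}

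We first check that admissible numbers are dense. Prescribe finitely many partial
quotients. Afterwards, given consecutive denominators $q_{n-1},q_n$, choose the
next partial quotient $a\in[q_n^n,q_n^n+k_0]$ so that $q_{n+1}=aq_n+q_{n-1}$ is
prime to $k_0$. This is possible by the Chinese remainder theorem, because
$q_{n-1}$ and $q_n$ are coprime. Then $\log Q_n\sim(n+1)\log q_n$, and
\eqref{eq:adm} holds.

\begin{proof}[Proof of Theorem \ref{th:main}]
Divide the circle by the kernel of the action, and choose an admissible $\alpha$
near $0$. Apply Theorem \ref{th:general} to the connected set
$U=M\setminus\Fix(S)$, taking $f$ close to $S_\alpha$. The map $f$ is
Hamiltonian, because the Hamiltonian group is $C^\infty$ closed \cite{On}. It is
mixing and its ergodic measures are as stated. A periodic orbit in $U$ would
carry another one, so $f$ is a pseudo-rotation. At a fixed point we have
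$Df=DS_\alpha$. The weights of the action there are non-zero and $\alpha$ is
irrational, so $f$ and all its iterates are non-degenerate.
\end{proof}

\subsection{Two local constructions}\label{sec:local}

A \textbf{tube} is an invariant open set $T\subset U$, with boundary of zero
volume, together with a symplectic identification $T\cong\T^2\times B$ of the
following kind. The set $B\subset\R^{2d-2}$ is open and bounded. In coordinates
$(\theta,y)\in\T^2$ and $v=(I,x,w)\in B$, where $w\in\R^{2d-4}$, we have
\[
\omega=dI\wedge d\theta+dx\wedge dy+\omega_{\rm std},\qquad
S_t(\theta,y,v)=(\theta+t,y,v).
\]
We set $\psi=\theta+y:T\to\T$. The tube is \textbf{$\delta$-thin} if
$\Vol(T)<\delta$ and every fiber of $\psi$ has diameter less than $\delta$ in
$M$. Every orbit in $T$ meets every fiber. So a $\delta$-thin tube lies within
distance $\delta$ of each of its orbits, and on it a given continuous function is
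uniformly close to a continuous function of $\psi$ when $\delta$ is small. The
next lemma is proved in Section \ref{sec:prelim}.

\begin{lemma}[Packing]\label{lem:pack}
For every invariant open set $V\subset U$ and every $\delta>0$, there are finitely
many disjoint $\delta$-thin tubes in $V$ which cover $V$ up to a set of volume
less than $\delta$.
\end{lemma}

Our first key result makes functions of $\psi$ almost decorrelate at all large
times.

\begin{prop}\label{prop:mix}
Let $T$ be a tube and $\eps>0$. Arbitrarily close to $S_\alpha$, there is a
diffeomorphism $F$ of $M$ such that:
\begin{enumerate}
\item $F=\lim W_nS_\alpha W_n^{-1}$, where the $W_n\in\Ham_c(T)$ are supported in
a common compact subset of $T$;
\item for every $\Phi\in C(\T)$ with zero integral,
\[
\limsup_{m\to\infty}\Big|\int_T\Phi(\psi\circ F^m)\,\Phi(\psi)\,d\Vol\Big|
\leq\eps\|\Phi\|^2\,\Vol(T).
\]
\end{enumerate}
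\end{prop}

Let $\cI=C(M/S)$ be the Banach space of continuous invariant functions, and let
$V\subset U$ be open and invariant. An operator $P$ on $\cI$ is \textbf{realizable
in $V$} if there is a sequence $h_n\in\Ham_c(V)$ with
\[
h_nS_\alpha h_n^{-1}\to S_\alpha,\qquad
\|\overline{u\circ h_n}-Pu\|\to0\quad\text{for all }u\in\cI.
\]
Such an operator is linear and positive, fixes the constants, preserves integrals
against $\Vol$, and satisfies $Pu=u$ outside $V$. The identity operator $1$ is
realizable in every $V$.

\begin{prop}\label{prop:av}
Let $u\in\cI\cap\cC$ and $\eps,\eta>0$. There are invariant open sets
$V_1,\dots,V_k\subset U$ with $\Vol(\overline{V_i})<\eta$, and operators $P_i$
realizable in $V_i$, such that $\|P_k\cdots P_1u\|<\eps$.
\end{prop}

\subsection{Mixing with a minimal number of ergodic measures}\label{sec:global}

We now prove Theorem \ref{th:general}, assuming the statements of Section
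\ref{sec:local}.

A \textbf{stage} consists of finitely many disjoint tubes and a map $f=HFH^{-1}$.
Here $H\in\Ham_c(U)$, the map $F$ equals $S_\alpha$ outside the tubes, and on each
tube $F$ is a limit of the kind described in item 1 of Proposition
\ref{prop:mix}. The map $f$ then belongs to $\cA_\alpha(U)$. We pass from one
stage to the next by the following lemma, in which $\osc$ denotes oscillation.

\begin{lemma}[Replacement]\label{lem:rep}
Let $f=HFH^{-1}$ be a stage, and let $V\subset U$ be an invariant open set which
contains every tube that it meets. Let $P$ be realizable in $V$, let $u\in\cI$,
let $\cF\subset C(M)$ be finite, and let $\delta>0$. Arbitrarily close to $f$,
there is a stage $f'=H'F'H'^{-1}$ with the following properties.
\begin{enumerate}
\item Outside $V$, the tubes and the map $F$ are unchanged. Moreover $H'=Hgh$,
where $g$ preserves each old tube in $V$ and is the identity elsewhere,
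$h\in\Ham_c(V)$, and $h=\Id$ if $P=1$.
\item The new tubes, that is, the tubes of $f'$ in $V$, are $\delta$-thin and
cover $V$ up to volume less than $\delta$.
\item Let $T$ be a new tube, $\varphi\in\cF$ and $\phi=\varphi\circ H'$. Then
\begin{enumerate}
\item $\osc_T\bar\phi<\delta$, and $|\int(\phi-\bar\phi)\,d\nu|<\delta$ for every
$F'$-invariant probability measure $\nu$ on $T$;
\item $\limsup_m|\int_T(\phi\circ F'^m)\,\phi\,d\Vol|
\leq(|\varphi|_f^2+\delta)\Vol(T)$.
\end{enumerate}
\item $|u\circ H^{-1}-(Pu)\circ H'^{-1}|_{f'}\leq\delta+\max_T\osc_Tu$, where $T$
ranges over the old tubes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_0$ equal $S_\alpha$ on $V$ and $F$ elsewhere. By the definition of a stage,
there is $g\in\Ham_c(V)$ as in item 1 with $gF_0g^{-1}$ as close to $F$ as we
like. Next choose $h$ from a sequence realizing $P$, with $hF_0h^{-1}$ very close
to $F_0$ and $\|\overline{u\circ h}-Pu\|<\delta$. Put $H'=Hgh$. Then
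$f''=H'F_0H'^{-1}$ is as close to $f$ as we like. In particular we may assume that
$|\varphi|_{f''}^2<|\varphi|_f^2+\delta/2$ for $\varphi\in\cF$. The uniform measure
on an orbit in $V$ is $F_0$-invariant, so
\begin{equation}\label{eq:mean}
\sup_V\bar\phi^{\,2}<|\varphi|_f^2+\delta/2 .
\end{equation}

The functions $\phi$ are now fixed. Let $\delta'>0$. By Lemma \ref{lem:pack}, choose
tubes as in item 2, so thin that $\osc_T\bar\phi<\delta$ and
$|\phi-c-\Phi\circ\psi|<\delta'$ on each of them. Here $c+\Phi$ is the restriction
of $\phi$ to one orbit in $T$, parametrized by $\psi$, and $c$ is its mean. Thus
$\Phi$ has zero integral, $\|\Phi\|\leq2\|\varphi\|$, and $c^2$ is bounded by
\eqref{eq:mean}. Define $F'$ by applying Proposition \ref{prop:mix} with
$\eps=\delta'$ in each new tube, and by $F'=F_0$ elsewhere. Since
$\int_T\Phi\circ\psi\,d\Vol=0$, the upper limit in 3(b) is at most
$(c^2+O(\delta'))\Vol(T)$. This gives 3(b) for small $\delta'$.

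Let $F_1$ equal $F'$ on $V$ and $S_\alpha$ elsewhere. It can be taken arbitrarily
close to $S_\alpha$. So we may assume that $f'$ is close to $f''$ and, by
openness, that
\[
|\phi-\bar\phi|_{F_1}<\delta,\qquad |u\circ h-Pu|_{F_1}<\delta.
\]
The first inequality completes 3(a). The function $u\circ h-Pu$ vanishes outside
$V$, so the second gives $|u\circ h-Pu|_{F'}<\delta$. The left side of item 4
equals $|u\circ gh-Pu|_{F'}$, which is therefore at most
$\|u\circ g-u\|+\delta$. Item 4 follows.
\end{proof}

We call $\Vol(V)$ the \emph{volume} of the replacement. The maps $f$ and $f'$ both
preserve $H(V)=H'(V)$, and they agree outside this set. Hence
\begin{equation}\label{eq:alltimes}
|C_m(\varphi,f')-C_m(\varphi,f)|\leq2\|\varphi\|^2\,\Vol(V)
\qquad\text{for \emph{all} }m.
\end{equation}

Put $\eps_j=2^{1-j}$. A stage is \textbf{$j$-good} if:
\begin{enumerate}
\item[(i)] $|\varphi_a|_f<\eps_j$ for $a\leq j$;
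\item[(ii)] each tube has volume less than $\eps_j$, and so does the complement in
$U$ of their union;
\item[(iii)] $\limsup_m|\int_{H(T)}(\varphi_a\circ f^m)\,\varphi_a\,d\Vol|
<\eps_j\Vol(T)$ for each tube $T$ and each $a\leq j$.
\end{enumerate}
The stage $S_\alpha$, with no tubes, is $0$-good.

\begin{claim}\label{cl:round}
From a $j$-good stage one can reach a $(j+1)$-good stage by finitely many
replacements of volume less than $\eps_j$, passing only through $j$-good stages.
Each new map can be taken in any neighborhood of the preceding one, specified
just before the replacement is made.
\end{claim}

\begin{proof}
We always take $\cF=\{\varphi_1,\dots,\varphi_{j+1}\}$. By openness and items 2 and
3(b), a replacement preserves $j$-goodness if $\delta$ is small and $f'$ is close
to $f$. It also preserves any finite list of inequalities $|\varphi|_f<c$ obtained
earlier. All replacements below are chosen in this way. A \emph{sweep} consists
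in taking the tubes $T$ of a stage one after the other, and making a replacement
with $V=T$ and $P=1$. By (ii), these replacements have volume less than $\eps_j$.

Fix $\varphi\in\cF$ and put $\eps=\eps_{j+1}/4$. We first achieve
$|\varphi|_f<4\eps$, where $f$ always denotes the current map.

\smallskip\noindent\textbf{Step 1.} Make a sweep with $\delta<\eps$. Let $H_1$ be
the resulting conjugacy, and let $u=\overline{\varphi\circ H_1}\in\cI\cap\cC$. On
each tube the conjugacy has not changed since the tube was created, so 3(a)
applies. Outside the tubes $F=S_\alpha$, so every $F$-invariant measure there
annihilates $\varphi\circ H_1-u$. Therefore
\[
|\varphi-u\circ H_1^{-1}|_f<\eps,\qquad \osc_Tu<\eps\ \text{ for every tube }T.
\]

\smallskip\noindent\textbf{Step 2.} Apply Proposition \ref{prop:av} to $u$, $\eps$
and $\eta=\eps_j$, and put $u_0=u$, $u_i=P_i\cdots P_1u$. Choose
$\delta_0<\eps/(2k)$ so small that the $\delta_0$-neighborhood of each $V_i$ has
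volume less than $\eps_j$, and each $u_i$ oscillates by less than $\eps/(2k)$ on
every $\delta_0$-thin tube. Make a second sweep, with $\delta\leq\delta_0$. The new
conjugacy is $H_2=H_1g$, where $g$ preserves each tube of Step 1 and is the
identity elsewhere. Thus $\|u\circ g-u\|<\eps$, and so
\[
|\varphi-u\circ H_2^{-1}|_f<2\eps.
\]

\smallskip\noindent\textbf{Step 3.} For $i=1,\dots,k$, make a replacement with the
operator $P_i$, the function $u_{i-1}$ and $\delta\leq\delta_0$, taking for $V$ the
union of $V_i$ and the tubes which meet it. All tubes remain $\delta_0$-thin, so
$\Vol(V)<\eps_j$. By item 4, after the $i$-th replacement the current conjugacy $H$
satisfies
\[
|\varphi-u_i\circ H^{-1}|_f<2\eps+i\eps/k.
\]
Since $\|u_k\|<\eps$, we end with $|\varphi|_f<4\eps=\eps_{j+1}$.

\smallskip
Carry out these steps for each $\varphi\in\cF$ in turn. This gives (i) for $j+1$.
Then make one more sweep, followed by a replacement with $P=1$ in which $V$ is the
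complement in $U$ of the closures of the tubes. Since
$|\varphi|_f^2<\eps_{j+1}$ for $\varphi\in\cF$, items 2 and 3(b) with small
$\delta$ give (ii) and (iii) for $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Start from $f_0=S_\alpha$ and apply Claim \ref{cl:round} for $j=0,1,2,\dots$. We
obtain stages $f_i$ and integers $j(i)\to\infty$ such that $f_i$ and $f_{i+1}$ are
$j(i)$-good and differ by a replacement of volume less than $\eps_{j(i)}$. We now
specify how small the successive replacements must be.

Once $f_i$ is constructed, use (ii) and (iii) to choose $m_i>m_{i-1}$ such that
$|C_m(\varphi_a,f_i)|<2\eps_{j(i)}$ for $a\leq j(i)$ and $m\geq m_i$. By
\eqref{eq:alltimes}, we have $|C_m(\varphi_a,f_{i+1})|<4\eps_{j(i)}$ for the same
$a$ and $m$. Once $f_{i+1}$ and $m_{i+1}$ are known, the inequalities
\begin{equation}\label{eq:window}
|\varphi_a|_f<\eps_{j(i)},\qquad |C_m(\varphi_a,f)|<4\eps_{j(i)}
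\qquad(a\leq j(i),\ m_i\leq m\leq m_{i+1})
\end{equation}
are thus finitely many open conditions on $f$, all satisfied by $f_{i+1}$.

Let $\cN_0$ be any closed neighborhood of $S_\alpha$. Inductively, take $f_{i+1}$ in
the interior of $\cN_i$. Then choose a closed neighborhood $\cN_{i+1}\subset\cN_i$
of $f_{i+1}$ on which \eqref{eq:window} holds, and whose diameter is at most
$2^{-i}$ for a complete metric on the diffeomorphism group. The $f_i$ converge to
a map $f\in\cN_0\cap\cA_\alpha(U)$ which satisfies \eqref{eq:window} for every $i$.
The intervals $[m_i,m_{i+1}]$ cover all large integers, so \eqref{eq:goal} holds.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Preliminaries on circle actions}\label{sec:normal}

Our sign convention is $\omega(X_G,\cdot)=-dG$. For the form $dI\wedge d\theta$ it
gives $\dot\theta=\partial_IG$ and $\dot I=-\partial_\theta G$.

An orbit whose stabilizer has finite order $k$ is an isotropic circle. By the
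equivariant isotropic neighborhood theorem (see \cite{GS}), it has arbitrarily
small invariant neighborhoods of the form
\begin{equation}\label{eq:normal}
(\R\times\Sigma)/\!\sim,\qquad(\theta+\tfrac1k,I,w)\sim(\theta,I,Rw).
\end{equation}
Here $\Sigma$ is a ball about the origin in $\R\times\R^{2d-2}$ with coordinates
$(I,w)$, and $R$ is unitary with $R^k=1$. The symplectic form is
$dI\wedge d\theta+\omega_{\rm std}$, and $S$ translates $\theta$. When $k=1$ the
neighborhood is $\T\times\Sigma$. Since the action is effective and $M$ is
connected, the points with non-trivial stabilizer form a closed set of zero
volume.

\subsection{Preliminary lemmas}

Besides Lemma \ref{lem:pack}, we need some standard estimates. For a
diffeomorphism $g$ of Euclidean space, put
\[
[g]_r=\max\{1,\ \|D^jg^{\pm1}\|^{1/j}:1\leq j\leq r\}.
\]
Maps of tubes are treated through their lifts, and maps of $M$ through a finite
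atlas. The symbol $C_r$ stands for constants which may change from line to line.

\begin{lemma}[Estimates]\label{lem:est}
Let $r\geq1$.
\begin{enumerate}
\item $[gg']_r\leq C_r[g]_r[g']_r$.
\item If $\|E-\Id\|_{C^r}\leq1$, then
$\|gEg^{-1}-\Id\|_{C^r}\leq C_r[g]_{r+1}^{C_r}\|E-\Id\|_{C^r}$.
\item Let $g,g'$ be the time-one maps of vector fields $X,X'$ with
$\|DX\|,\|DX'\|\leq1$ and with $C^{r+1}$ norms at most $A$, where $A\geq2$. Then
\[
[g]_r\leq A^{C_r},\qquad\|g'g^{-1}-\Id\|_{C^r}\leq A^{C_r}\|X'-X\|_{C^r}.
\]
\item If $\sum_n\|E_n-\Id\|_{C^s}<\infty$ for every $s$, then $E_1\cdots E_n$
converges in $C^\infty$. The limit tends to $\Id$ when all these sums tend to $0$.
\end{enumerate}
\end{lemma}

\subsection{Proofs of the lemmas}

\subsubsection*{(a) Proof of Lemma \ref{lem:pack}: packing}
Take a chart $\T\times\Sigma$ around a free orbit, and rename its angle coordinate
$\psi$. Let $K$ be a small open coordinate cube in $\Sigma$. Replace the square
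factor of $K$ in the first symplectic plane of $\R^{2d-2}$ by the inscribed open
disc minus its center. This gives a subset $K'$ of relative volume $\pi/4$. Let
$(x',y)$ be action-angle coordinates on the punctured disc, and put
$\theta=\psi-y$ and $x=x'+I$. Then
\[
dI\wedge d\psi+dx'\wedge dy=dI\wedge d\theta+dx\wedge dy.
\]
So $\T\times K'$ is a tube, and the fibers of $\theta+y$ are the sets
$\{t\}\times K'$. It is $\delta$-thin if $K$ is small.

Any invariant open set contains finitely many disjoint sets $\T\times K$, with $K$
as small as desired, which fill half of its volume. The corresponding tubes fill
more than a third of it. Remove their closures and repeat finitely many
times.\qed

\subsubsection*{(b) Proof of Lemma \ref{lem:est}: estimates}
Item 1 follows from the Fa\`a di Bruno formula. For item 2, differentiate
\begin{equation}\label{eq:mvt}
g\circ E-g=\int_0^1Dg\big(\Id+t(E-\Id)\big)\cdot(E-\Id)\,dt
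\end{equation}
and compose with $g^{-1}$.

For item 3, the $j$-th derivative of the flow solves a linear equation with
coefficient $DX$. Its inhomogeneous term is a polynomial in the derivatives of $X$
and the lower derivatives of the flow. Gronwall's inequality and induction give
the first bound. The same argument, applied to the $s$-derivative of the flow of
$X+s(X'-X)$, bounds $\|g'-g\|_{C^r}$ by $A^{C_r}\|X'-X\|_{C^r}$. Composing with
$g^{-1}$ gives the second bound.

For item 4, composing on the right with $E_n$ multiplies the $C^{s-1}$ norm of the
derivative by at most $1+C_s\|E_n-\Id\|_{C^s}$, as soon as
$\|E_n-\Id\|_{C^s}\leq1$. So the derivatives of the partial products stay bounded,
and \eqref{eq:mvt} bounds their successive differences.\qed

\section{Proof of Proposition \ref{prop:mix}}\label{sec:mix}

We first describe the idea. The conjugacy will be a product
$W_n=c_{n_0}\cdots c_n$. The factor $c_n$ contains a small translation of $y$ which
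depends on $q_n\theta$, and a long product of shears which magnifies small
displacements by about $Q_{n+1}^3$. These shears magnify the translation in
$c_{n+1}$ enough to destroy correlations, even at the closest returns of the
rotation.

Two cancellations make the process converge in spite of this magnification.
\begin{enumerate}
\item[i.] The shears are switched on one at a time as $q_n\theta$ varies. At any
given point, all factors of $c_n$ but one cancel in $c_nS_\alpha c_n^{-1}$.
\item[ii.] The map $c_n$ commutes with $S_\alpha$ except on a set where $c_{n-1}$ is
the identity. So the error made at step $n$ is never conjugated by $c_{n-1}$.
\end{enumerate}

\subsection{Parameters and phases}

Choose a compact set $B'\subset B$ whose complement has relative volume less than
$\eps/8$, and a function $\chi\in C_c^\infty(B)$ equal to $1$ near $B'$. The
integer $n_0$ will be large. Constants may depend on $\alpha,B,\chi$, but not on
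$n_0$ or $n$.

Let $p_n$ be the integer nearest to $q_n\alpha$, and set
\[
\beta_n=q_n\alpha-p_n,\quad \gamma_n=\frac{\beta_n}{\beta_{n-1}},\quad
\eta_n=2^{-n},\quad K_n=\lceil\log Q_{n+1}\rceil,\quad
\kappa_n=\frac{\eta_n}{K_n}.
\]
Let $N_n$ be the least power of $2$ with $N_n\geq q_n^2\kappa_n^{-3}$.

A quantity depending on $n$ is \emph{tame} if it is $O(Q_n^c)$ for every $c>0$. It
is \emph{negligible} if its product with $Q_n$ is tame. A function is tame, or
negligible, if each of its $C^r$ norms is. The theory of continued fractions gives
$q_n<Q_n\leq2q_{n+1}$ and $2^n\leq4q_n^2$. Hence, by \eqref{eq:adm}, the numbers
$q_n$, $Q_{n-1}$, $K_n$, $\kappa_n^{-1}$, $N_n$ are tame, and $\beta_n,\gamma_n$ are
negligible. In particular we may assume, for $n\geq n_0-1$, that
\begin{equation}\label{eq:large}
|\beta_n|+|\gamma_n|\leq\kappa_n^2,\qquad 2N_n\leq Q_n,\qquad
Q_{n+1}\geq Q_n^{10},\qquad q_{n+1}\geq2q_n.
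\end{equation}

Write $\{t\}$ for the fractional part. For small $\kappa$, let
$s_\kappa:\T\to[-\frac12,\frac12]$ be a smooth odd function with
\[
s_\kappa(t)=\{t\}-\tfrac12\ \text{ if }\dz t\geq\kappa,\qquad
\|s_\kappa\|_{C^r}\leq C_r\kappa^{-r}.
\]
Its primitive $\hat s_\kappa$ vanishing at $0$ is periodic and bounded by $1$. The
\emph{phase} at step $n$ is
\[
\sigma_n(\theta)=q_n\theta-\gamma_n\,s_{\eta_{n-1}}(q_{n-1}\theta)\in\T .
\]
It differs from $q_n\theta$ by a negligible function bounded by $\kappa_n^2$. Its
increment is
\[
\sigma_n(\theta+\alpha)-\sigma_n(\theta)=\beta_n-\gamma_n\big(
s_{\eta_{n-1}}(q_{n-1}\theta+\beta_{n-1})-s_{\eta_{n-1}}(q_{n-1}\theta)\big).
\]
This is also negligible and bounded by $\kappa_n^2$. By the choice of $\gamma_n$,
\begin{equation}\label{eq:inv}
\sigma_n(\theta+\alpha)=\sigma_n(\theta)\qquad\text{if }
\dz{q_{n-1}\theta}\geq2\eta_{n-1}.
\end{equation}

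\subsection{The shears}\label{sec:shears}

The shears are chosen so that we can follow their effect on a function
$\xi x+\zeta y$ modulo $1$, with $\xi,\zeta$ integers. We start from
$(\xi_{n_0-1},\zeta_{n_0-1})=(0,1)$.

Fix $n\geq n_0$, and abbreviate $N=N_n$ and $s=s_{\kappa_n}$. Suppose that $\zeta$ is
odd and $0\leq\xi\leq N\zeta$. As $N$ is a power of $2$, there is an integer
$L\in[N^2,N^2+2N)$ such that $2N$ divides $\xi+L\zeta$. Put
\begin{equation}\label{eq:step}
\xi'=\xi+L\zeta,\qquad\zeta'=\zeta+\xi'/N.
\end{equation}
Then $\zeta'$ is odd, $0\leq\xi'\leq N\zeta'$, and $N\zeta\leq\zeta'\leq2N\zeta$.
Modulo $1$ we have
\begin{equation}\label{eq:char}
\begin{aligned}
\xi x+\zeta\big(y+s(Lx)\big)&=\xi'x+\zeta y+\tfrac12
&&\text{if }\dz{Lx}\geq\kappa_n,\\
\xi'\big(x+s(y)/N\big)+\zeta y&=\xi'x+\zeta'y
&&\text{if }\dz{y}\geq\kappa_n.
\end{aligned}
\end{equation}

Starting from $(\xi_{n-1},\zeta_{n-1})$, repeat \eqref{eq:step} until the second
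entry first reaches $Q_{n+1}^3$. Call the result $(\xi_n,\zeta_n)$, and let
$L_1,\dots,L_k$ be the integers used. Since $N_{n+1}\geq N_n$, the process can be
continued at step $n+1$. By induction and \eqref{eq:large},
\begin{equation}\label{eq:zeta}
Q_{n+1}^3\leq\zeta_n\leq Q_{n+1}^4,\qquad N^k\leq Q_{n+1}^4.
\end{equation}
In particular $2k+1\leq K_n$ if $n_0$ is large.

Define invariant Hamiltonians on $T$ by
\[
\Gamma_0=\frac{\chi\,x}{N},\qquad
\Gamma_{2a-1}=\frac{\chi\,\hat s(L_ax)}{L_a},\qquad
\Gamma_{2a}=-\frac{\chi\,\hat s(y)}{N}\qquad(1\leq a\leq k).
\]
Where $\chi=1$, their time-one maps are $y\mapsto y+1/N$, $y\mapsto y+s(L_ax)$ and
$x\mapsto x+s(y)/N$, respectively.

For $0\leq i\leq2k$, put $b_i=6\eta_n-i\kappa_n$. Choose $\tilde\rho_i:\T\to[0,1]$ with
$\|\tilde\rho_i\|_{C^r}\leq C_r\kappa_n^{-r}$, equal to $0$ where
$\dz t\leq b_i-\kappa_n/2$ and to $1$ where $\dz t\geq b_i$. All these functions
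vanish where $\dz t\leq5\eta_n$. Let $\rho_0(t)=\{t\}^2\tilde\rho_0(t)$, and let
$\rho_i=\tilde\rho_i$ for $i\geq1$. Finally, let $g_i$ be the time-one map of
$G_i=\rho_i(\sigma_n(\theta))\,\Gamma_i$, and set
\[
c_n=g_0\circ g_1\circ\dots\circ g_{2k},\qquad
E_n=S_{-\alpha}\,c_n\,S_\alpha\,c_n^{-1}.
\]

\begin{lemma}\label{lem:level}
If $n_0$ is large, the following hold for all $n\geq n_0$.
\begin{enumerate}
\item Along the concatenated flow lines defining $c_n$, the functions $\sigma_n$ and
$q_{n-1}\theta$ vary by at most $\kappa_n^2$, and $v$ varies by at most $\eta_n$.
\item $c_n=\Id$ where $\dz{q_n\theta}\leq4\eta_n$, and $E_n=\Id$ where
$\dz{q_{n-1}\theta}\geq3\eta_{n-1}$.
\item $[c_n]_r\leq Q_{n+1}^{C_r}$.
\item $E_n-\Id$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The derivatives of $G_i$ with respect to $I,y,w$ are at most $C/N$, and
$|\partial_\theta G_i|\leq Cq_n/(\kappa_nN)$. There are at most $K_n$ factors. So
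$\theta$ varies by at most $C\eta_n\kappa_n^2/q_n^2$, and $v$ by at most
$C\eta_n\kappa_n/q_n$. As $|\sigma_n'|\leq2q_n$, the assertion follows.

2. Near a point with $\dz{q_n\theta}\leq4\eta_n$, all the $G_i$ vanish. Now let $z$
satisfy $\dz{q_{n-1}\theta}\geq3\eta_{n-1}$. By item 1, the flow lines leading from
$c_n^{-1}(z)$ to $z$ stay in $\{\dz{q_{n-1}\theta}>2\eta_{n-1}\}$. There
$G_i\circ S_\alpha=G_i$ by \eqref{eq:inv}, so their images under $S_\alpha$ are again
flow lines. Hence $E_n(z)=z$.

3. For even $i$, the Hessian of $G_i$ is bounded by
$Cq_n^2\kappa_n^{-2}/N\leq C\kappa_n$. For $i=2a-1$, the same bound holds after the
linear symplectic change of coordinates $(x,y)\mapsto(L_ax,y/L_a)$. In these
coordinates the vector fields have derivative at most $1$, and $C^r$ norm at most
$N^{C_r}$. Lemma \ref{lem:est}(3) applies, and undoing the change of coordinates
costs a power of $N$. Thus $[g_i]_r\leq N^{C_r}$. We conclude by Lemma
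\ref{lem:est}(1) and \eqref{eq:zeta}.

4. When $c_nS_\alpha c_n^{-1}$ is evaluated near a point $z$, all values of
$\sigma_n$ met along the way are within $4\kappa_n^2$ of $\sigma_n(z)$. The sets
$\{\dz t\geq b_0-\kappa_n/2\}$ and $\{b_i-\kappa_n/2\leq\dz t\leq b_i\}$, $i\geq1$, are
at mutual distance at least $\kappa_n/2$. So there is an index $i$ such that, on
this range of values, $\rho_j=0$ for $j<i$ and $\rho_j=1$ for $j>i$.

The factors with $j<i$ act as the identity. Those with $j>i$ act as the time-one
maps of the $\Gamma_j$, which commute with $S_\alpha$, and so they cancel. Near $z$
we are left with
\[
E_n=(S_{-\alpha}\,g_i\,S_\alpha)\,g_i^{-1}.
\]
The map in parentheses is the time-one map of $G_i\circ S_\alpha$. The function
$G_i\circ S_\alpha-G_i$ is negligible, uniformly in $i$, because the increment of
$\sigma_n$ is negligible and $\rho_i,\Gamma_i,\sigma_n'$ are tame. Lemma
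\ref{lem:est}(3), applied in the coordinates of item 3, finishes the proof.
\end{proof}

\subsection{Convergence}

Put $W_n=c_{n_0}\cdots c_n$, with $W_n=\Id$ for $n<n_0$, and
$F_n=W_nS_\alpha W_n^{-1}$. All the $W_n$ are supported in
$\T^2\times\operatorname{supp}\chi$. By Lemma \ref{lem:level}(2), the maps $E_n$ and
$c_{n-1}$ have disjoint supports, so they commute. Hence
\[
F_n=F_{n-1}\circ W_{n-1}E_nW_{n-1}^{-1}=F_{n-1}\circ W_{n-2}E_nW_{n-2}^{-1}.
\]
Lemma \ref{lem:level}(3) and \eqref{eq:large} give $[W_{n-2}]_r\leq Q_{n-1}^{C_r}$,
which is tame. By Lemma \ref{lem:level}(4) and Lemma \ref{lem:est}(2),
\[
\|W_{n-2}E_nW_{n-2}^{-1}-\Id\|_{C^r}\leq C_r\,Q_n^{-1/2}.
\]
By Lemma \ref{lem:est}(4), the $F_n$ converge to a map $F$, and $F\to S_\alpha$ as
$n_0\to\infty$. In particular $F$ is a diffeomorphism for large $n_0$. This proves
item 1 of Proposition \ref{prop:mix}.

\subsection{From shears to Proposition \ref{prop:mix}}

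Outside a small set, $\psi\circ W_n$ is given by an explicit formula. Put
\[
t_j(\theta)=\{q_j\theta\}-\gamma_j\big(\{q_{j-1}\theta\}-\tfrac12\big)\in\R,
\qquad\Lambda_j=\zeta_{j-1}/N_j .
\]

\begin{claim}\label{cl:formula}
If $n_0$ is large and $n\geq n_0$, then outside a set of volume at most
$\eps\Vol(T)/4$ the function $\psi\circ W_n$ coincides with
\[
\psi_n=\theta+\xi_nx+\zeta_ny+\sum_{j=n_0}^n\Lambda_j\,t_j(\theta)^2+\mathrm{const}
\pmod 1 .
\]
\end{claim}

\begin{proof}
Follow a point $z=(\theta,y,v)$ through all the factors $g_i$ of $W_n$. Discard $z$
in each of the following cases:
\begin{itemize}
\item $v\notin B'$;
\item $\dz{q_j\theta}<7\eta_j$ for some $j\geq n_0-1$;
\item on entering one of the shears of some $c_j$, the argument of $s_{\kappa_j}$
(namely $L_ax$ or $y$) is within $\kappa_j$ of an integer.
\end{itemize}
All factors preserve volume, so each shear of $c_j$ discards a proportion at most
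$C\kappa_j$ of $T$. The total proportion discarded is at most
$\eps/8+C\sum_{j\geq n_0-1}\eta_j\leq\eps/4$.

Suppose $z$ is not discarded. By Lemma \ref{lem:level}(1), its whole path stays in
the interior of $\{\chi=1\}$. There each $G_i$ depends only on $(\theta,x)$ or only on
$(\theta,y)$, so $\theta$ is constant along the path. Moreover
$\dz{\sigma_j(\theta)}>6\eta_j$ and $\{\sigma_j(\theta)\}=t_j(\theta)$. So, on the
coordinates $(x,y)$, the factor $g_0$ of $c_j$ acts by
$y\mapsto y+t_j(\theta)^2/N_j$, and the other factors act by the shears in
\eqref{eq:char}.

Now pull back $\psi=\theta+y$ by the factors, from left to right. In $c_j$, the
factor $g_0$ adds $\Lambda_jt_j^2$. By \eqref{eq:char}, the remaining factors turn
$\xi_{j-1}x+\zeta_{j-1}y$ into $\xi_jx+\zeta_jy$ plus a constant.
\end{proof}

We have $\psi_n\circ S_{m\alpha}-\psi_n=m\alpha+D_{n,m}(\theta)$, where
\[
D_{n,m}(\theta)=\sum_{j=n_0}^n\Lambda_j\big(t_j(\theta+m\alpha)^2-t_j(\theta)^2\big).
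\]

\begin{claim}\label{cl:osc}
Let $n\geq p\geq n_0+2$ and $Q_{p-1}^{1/2}\leq m<Q_p^{1/2}$. For every integer
$l\neq0$,
\[
\Big|\int_\T e^{2\pi ilD_{n,m}(\theta)}\,d\theta\Big|\leq\frac{8}{Q_{p-1}}.
\]
\end{claim}

\begin{proof}
Put $a_j(\theta)=\lfloor\{q_j\theta\}+m\beta_j\rfloor$. Then
$\{q_j(\theta+m\alpha)\}-\{q_j\theta\}=m\beta_j-a_j$. Since
$\gamma_j\beta_{j-1}=\beta_j$, we get
\[
\Delta_j:=t_j(\theta+m\alpha)-t_j(\theta)=\gamma_ja_{j-1}-a_j .
\]
The set $\{a_j\neq0\}$ has measure at most $m/Q_j$. So the set $Z$ on which
$a_j\neq0$ for some $j\geq p$ has measure at most $2Q_p^{-1/2}$. On the other hand,
$a_{p-2}$ never vanishes, because $m\geq Q_{p-2}$.

The two sets $A_j=\{a_j=0,\ a_{j-1}\neq0\}$, for $j=p-1$ and $j=p$, are therefore
disjoint and cover $\T\setminus Z$. On $A_j\setminus Z$ we have $\Delta_k=0$ for all
$k>j$, and so $D_{n,m}=D_{j,m}$. Thus
\begin{equation}\label{eq:split}
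\Big|\int_\T e^{2\pi ilD_{n,m}}\Big|\leq4Q_p^{-1/2}
+\sum_{j=p-1}^{p}\Big|\int_{A_j}e^{2\pi ilD_{j,m}}\Big|.
\end{equation}

Fix $j\in\{p-1,p\}$. Cut the circle at the points where $q_k\theta$ or
$q_k(\theta+m\alpha)$ is an integer for some $k$ with $n_0-1\leq k\leq j$. This gives at
most $4q_j$ intervals, and $A_j$ is a union of some of them, up to endpoints. On each
interval and for $n_0\leq k\leq j$, the function $\Delta_k$ is constant with
$|\Delta_k|\leq2$, and $t_k$ is affine with slope
$t_k'=q_k-\gamma_kq_{k-1}\in[q_k/2,2q_k]$. So $D_{j,m}$ is affine, with slope
$2\sum_{k=n_0}^j\Lambda_k\Delta_kt_k'$.

On $A_j$ we have $|\Delta_j|\geq|\gamma_j|\geq1/Q_j$. By \eqref{eq:zeta} and
\eqref{eq:large}, the term $k=j$ of the slope has absolute value at least
$q_jQ_j^2/N_j\geq2q_jQ_j$. The other terms add up to at most
$8\sum_{k=n_0}^{j-1}Q_k^5\leq Q_j$. Hence each interval in $A_j$ contributes at most
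$1/(\pi q_jQ_j)$, and the integral over $A_j$ is at most $2/Q_j$. Substituting in
\eqref{eq:split} proves the claim.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:mix}]
Let $\Phi\in C(\T)$ have zero integral. Change variables by $W_n$ and apply Claim
\ref{cl:formula}. We find that $\int_T\Phi(\psi\circ F_n^m)\,\Phi(\psi)\,d\Vol$ differs
by at most $\eps\|\Phi\|^2\Vol(T)$ from
\[
\int_T\Phi(\psi_n\circ S_{m\alpha})\,\Phi(\psi_n)\,d\Vol
=\Vol(T)\sum_{l\neq0}|\widehat\Phi(l)|^2\int_\T
e^{2\pi il(m\alpha+D_{n,m}(\theta))}\,d\theta .
\]
This identity is obtained by integrating first in $y$, using that $\zeta_n$ is a
non-zero integer. For $m,p,n$ as in Claim \ref{cl:osc}, the right side has absolute
value at most $8\|\Phi\|^2\Vol(T)/Q_{p-1}$. Let $n\to\infty$ with $m$ fixed, and then
let $m\to\infty$. This gives item 2.
\end{proof}

\section{Proof of Proposition \ref{prop:av}}\label{sec:av}

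Near each orbit in $U$ we construct realizable operators which spread mass along
short segments in the orbit space. Together they define a Markov chain on $M/S$
whose only stationary probability measure on $U/S$ is the volume. We then
approximate the long time evolution of this chain by finite products.

\subsection{Local averaging operators}

\begin{lemma}\label{lem:localav}
Every orbit in $U$ has arbitrarily small invariant open neighborhoods $O\subset V$
for which there are operators $P_1,\dots,P_{2d-1}$ on $\cI$ and a constant $c>0$
such that:
\begin{enumerate}
\item $1+\frac1J(P_i-1)$ is realizable in $V$, for every $i$ and every integer
$J\geq1$;
\item if $u\in\cI$ is non-negative, then $P_1\cdots P_{2d-1}u\geq c\int_Ou\,d\Vol$ at
every point of $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $V$ of the form \eqref{eq:normal}, and write $v=(I,w)\in\Sigma$. Invariant
functions on $V$ are the functions on $\Sigma$ preserved by $R$. Fix a function
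$b\in C_c^\infty(\Sigma)$, a linear form $\lambda$ on $\R^{2d-2}$, and a function
$\rho\in C_c^\infty((0,1))$ equal to $1$ on $[\frac14,\frac34]$. Neither $b$ nor
$\lambda$ needs to be preserved by $R$.

\smallskip\noindent\textbf{Step 1: the conjugacies.} Let $q=q_n$ run through the terms
prime to $k_0$, and put $N=Jkq$. Since $q$ is prime to $k$, the box
$(0,1/N)\times\Sigma$ has $q$ disjoint embedded images in $V$ under the powers of
$S_{1/q}$. On this box, define
\[
G=\frac{\rho(s_1)\,b(v)\sin2\pi s_2}{2\pi N^2},\qquad
s_1=N\theta,\quad s_2=N^2\big(\theta+\lambda(w)\big).
\]
Extend $G$ to the other boxes so that it is preserved by $S_{1/q}$, and by zero to
the rest of $M$. Let $h\in\Ham_c(V)$ be its time-one map.

Let $X_\lambda$ and $X_b$ denote Hamiltonian vector fields in the variable $w$ alone.
The first is constant and satisfies $\lambda(X_\lambda)=0$. With $\tau=1/N$, Hamilton's
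equations give
\begin{align*}
\dot s_1&=\frac{\tau}{2\pi}\,\rho\,\partial_Ib\,\sin2\pi s_2,\\
\dot s_2&=\frac1{2\pi}\,\rho\,\big(\partial_Ib+\lambda(X_b)\big)\sin2\pi s_2,\\
\dot I&=-\rho\,b\cos2\pi s_2-\frac{\tau}{2\pi}\,\rho'\,b\sin2\pi s_2,\\
\dot w&=\rho\,b\cos(2\pi s_2)\,X_\lambda+\frac{\tau^2}{2\pi}\,\rho\sin(2\pi s_2)\,X_b .
\end{align*}
Regard $(s_1,s_2,v)$ as independent variables in $(0,1)\times\T\times\Sigma$. The
equations define a compactly supported vector field which depends smoothly on
$\tau\in[0,1]$. Let $\Psi_\tau$ be its time-one map, and let $\pi_\tau$ be the
$\Sigma$-component of $\Psi_\tau$. On the box, $h(\theta,v)=(s_1'/N,v')$, where
\[
(s_1',s_2',v')=\Psi_\tau\big(N\theta,\,N^2(\theta+\lambda(w)),\,v\big).
\]
The same holds for the inverses, so $[h]_r\leq C_rN^{C_r}$. As $h$ commutes with
$S_{1/q_n}$,
\[
hS_\alpha h^{-1}=S_{p_n/q_n}\circ hS_{\alpha-p_n/q_n}h^{-1},
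\]
where $p_n$ is the integer nearest to $q_n\alpha$. By \eqref{eq:adm},
$|\alpha-p_n/q_n|$ decays faster than every power of $q_n$. So Lemma \ref{lem:est}(2)
gives $hS_\alpha h^{-1}\to S_\alpha$.

\smallskip\noindent\textbf{Step 2: the limit operator.} In time $1$, the orbit
corresponding to $v$ crosses each of the $q$ boxes $k$ times, above the points
$R^av$ with $0\leq a<k$. For $u\in\cI$ this gives
\[
\overline{u\circ h}(v)-u(v)=\frac1{Jk}\sum_{a=0}^{k-1}\int_0^1
\Big(u\big(\pi_\tau(s_1,\,Ns_1+N^2\lambda(R^aw),\,R^av)\big)-u(v)\Big)ds_1 .
\]
As $N\to\infty$, the maps $\pi_\tau$ converge uniformly to $\pi_0$. The second argument
goes once around $\T$ on each $s_1$-interval of length $1/N$. By uniform continuity,
the right side converges uniformly in $v$ to $\frac1J(Pu-u)(v)$, where
\[
Pu(v)=\frac1k\sum_{a=0}^{k-1}\int_0^1\!\!\int_\T
u\big(\pi_0(s_1,s_2,R^av)\big)\,ds_2\,ds_1 .
\]
Set $Pu=u$ outside $V$. The operator $P$ does not depend on $J$, and it satisfies
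item 1.

\smallskip\noindent\textbf{Step 3: the lower bound.} Choose linear forms
$\lambda_1,\dots,\lambda_{2d-1}$ such that the vectors $Y_i=(-1,X_{\lambda_i})$ form a
basis of $\R^{2d-1}$. Choose $b$ equal to a small constant $b_0>0$ on the ball
$\frac12\Sigma$, and let $P_i$ be the operator associated with $b$ and $\lambda_i$. For
$v\in\frac14\Sigma$ and $s_1\in[\frac14,\frac34]$, the equations with $\tau=0$ give
\[
\pi_0(s_1,s_2,v)=v+b_0\cos(2\pi s_2)\,Y_i .
\]
The law of $\cos2\pi s_2$ has density at least $1/\pi$ on $[-1,1]$. So, for $u\geq0$,
there is a constant $c'>0$ independent of $u$ with
\[
P_iu(v)\geq c'\int_{-b_0}^{b_0}u(v+tY_i)\,dt\qquad(v\in\tfrac14\Sigma).
\]
If $b_0$ is small and $v$ is near $0$, we can apply this inequality $2d-1$ times. It
bounds $P_1\cdots P_{2d-1}u(v)$ below by a constant times the integral of $u$ over the
parallelepiped $v+\sum_i[-b_0,b_0]Y_i$. There is a ball $\Sigma_0$ about $0$ which is
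contained in this parallelepiped for every $v\in\Sigma_0$. Item 2 holds for the
invariant open set $O$ corresponding to $\Sigma_0$.
\end{proof}

\subsection{From local operators to Proposition \ref{prop:av}}

Cover $U$ by countably many sets $O$ from Lemma \ref{lem:localav}, chosen so that the
corresponding sets $V$ lie in $U$ and satisfy $\Vol(\overline V)<\eta$. List all the
associated operators as $P_1,P_2,\dots$, with repetitions if there are only finitely
many, and put
\[
\Pi=\sum_{i\geq1}2^{-i}P_i .
\]
This is a positive operator on $C(M/S)$ which fixes the constants. A finite signed
measure $\nu$ on $M/S$ is \emph{stationary} if $\Pi^*\nu=\nu$. The image of $\Vol$,
still written $\Vol$, is stationary. So is every measure carried by
$(M\setminus U)/S$. The next claim is the usual uniqueness argument for irreducible
Markov chains.

\begin{claim}\label{cl:stat}
The restriction to $U/S$ of a stationary probability measure is a multiple of
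$\Vol$.
\end{claim}

\begin{proof}
Let $\mu$ be a non-zero positive stationary measure carried by $U/S$. For each set $O$
of the cover, $\Pi^{2d-1}$ dominates a positive multiple of the product in Lemma
\ref{lem:localav}(2). Hence $\mu\geq c_O\,\mu(O)\,\Vol|_O$ with $c_O>0$. If $\mu$ charges
$O$, it therefore charges every set of the cover which meets $O$. Since $U$ is
connected, it charges all of them. Thus $\Vol$ is absolutely continuous with respect
to $\mu$. In particular, two such measures $\mu$ are never mutually singular.

Now let $\nu$ be a stationary probability measure. The signed measure
$\nu'=\nu|_{U/S}-\nu(U/S)\Vol$ is stationary and has total mass $0$. Its positive and
negative parts satisfy $\Pi^*\nu'_\pm\geq\nu'_\pm$, and so they are stationary, because
$\Pi^*$ preserves mass. They are mutually singular and have equal mass. Hence both
vanish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:av}]
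By Claim \ref{cl:stat}, every stationary probability measure annihilates
$u\in\cI\cap\cC$. For any points $z_n\in M/S$, the weak limits of the measures
$\frac1n\sum_{j<n}(\Pi^*)^j\delta_{z_n}$ are stationary. It follows that
$\frac1n\sum_{j<n}\Pi^ju\to0$ uniformly. So $u$ lies in the closure of the range of
$1-\Pi$.

The operator $e^{t(\Pi-1)}=\sum_je^{-t}\frac{t^j}{j!}\Pi^j$ has norm $1$. The Poisson
weights are unimodal, so
\[
\|e^{t(\Pi-1)}(1-\Pi)\|\leq2\max_je^{-t}\frac{t^j}{j!}\longrightarrow0
\qquad(t\to\infty).
\]
Hence $\|e^{t(\Pi-1)}u\|<\eps$ for some positive integer $t$. The same inequality
holds with $\Pi-1$ replaced by a partial sum $A=\sum_{i\leq a}2^{-i}(P_i-1)$, for $a$
large. By the Lie product formula for bounded operators,
\[
e^{tA}=\lim_{J\to\infty}\Big(\prod_{i\leq a}\Big(1+\frac{P_i-1}{2^iJ}\Big)\Big)^{tJ}
\]
in operator norm. By Lemma \ref{lem:localav}(1), each factor is realizable in one of
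the sets $V$. For large $J$, this finite product has the required properties.
\end{proof}

\end{document}
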